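\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,enumerate,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
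\newcommand{\defn}[1]{{\bf #1}}

\begin{document}

\title[Zeros of linear recurrences via valuations and heights]{Quadratic bounds for zeros of linear recurrences via valuations and heights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a non-degenerate linear recurrence of order $t$ whose characteristic roots lie in a fixed $p$-adic field has $O(t^2)$ zeros, with no assumption of good reduction. The same follows for roots in a fixed finitely generated field of characteristic zero. The main step, valid over every field of characteristic zero, is that a sufficiently fast growing sequence of integers contains at most $6t$ zeros.
\end{abstract}

\maketitle

\section{Introduction}

Our main result is a Skolem--Mahler--Lech theorem with a quadratic bound.

\begin{theorem}\label{t:main}
Let $K$ be a finite extension of $\Q_p$, with ramification index $e$ and residue field of cardinality $q$. Let $u$ be a non-degenerate linear recurrence of order $t$ whose characteristic roots lie in $K$. Then
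$$|\{n\in\Z : u(n)=0\}|\leq 600\,p^2eq\,t^2.$$
\end{theorem}

In particular, a non-degenerate recurrence with roots in a number field of degree $d$ has at most $2400\cdot 2^d\,t^2$ zeros.

\subsection{Background and motivation}
By a \defn{linear recurrence} over a field of characteristic $0$ we mean a function on $\Z$ of the form
\begin{equation}\label{e:rec}
u(n)=\sum_{i=1}^k P_i(n)\alpha_i^n,
\end{equation}
where $k\geq1$, the \defn{roots} $\alpha_i$ are distinct and non-zero, and the $P_i$ are non-zero polynomials. Its \defn{order} is $\sum_i(\deg P_i+1)$. It is \defn{simple} if the $P_i$ are constant, and \defn{non-degenerate} if no $\alpha_i/\alpha_j$ with $i\neq j$ is a root of unity.

By the theorem of Skolem, Mahler and Lech, a non-degenerate recurrence has finitely many zeros. Schlickewei \cite{Schl} bounded their number in terms of the order and the degree of a number field containing the data. The dependence on the field was removed by Evertse, Schlickewei and Schmidt \cite{ESS} for simple recurrences, and by Schmidt \cite{Sch} in general. The best published bounds are due to Amoroso and Viada \cite{AV09,AV11}:

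\begin{fact}\label{f:AV}
A non-degenerate recurrence of order $t$ has at most $\exp\exp(70t)$ zeros, and at most $(8t)^{4t^5}$ if it is simple.
\end{fact}

In the other direction, Bavencoffe and B\'ezivin \cite{BB} give examples with about $t^2/2$ zeros. It is an open problem whether the number of zeros is polynomially bounded in $t$. (The problem of \emph{computing} the zeros is a separate one; see the recent preprints \cite{Sk1,Sk2}.)

Skolem's $p$-adic method gives a bound linear in $t$, but it requires a prime at which all the roots are units. So the resulting bound of van der Poorten and Schlickewei \cite{vdPS} depends on the number of primes dividing the roots, and is not uniform even over a fixed number field. Theorem~\ref{t:main} says that any prime can be used, at the cost of one more factor of $t$. This gives a polynomial bound over each fixed $p$-adic or finitely generated field, and more generally for roots of bounded degree over such a field (Corollary~\ref{c:fg}). We do not settle the problem in full, since our constant depends on the field.

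The proof has a local and a global part. At a bad prime, we group the roots by valuation. On each interval where one group dominates, a zero of $u$ must be $p$-adically very close to a zero of that group. This arranges the zeros in $O(t)$ sequences, each growing like a tower of exponentials (Section~\ref{s:padic}). The global part, Theorem~\ref{t:sparse}, shows that each such sequence has length $O(t)$.

The quantitative Subspace Theorem \cite{EF} is not enough for this second step. The number of exceptional ranges it allows is exponential in $t$, and so is the number of subsums of \eqref{e:rec} which might vanish. Instead we treat all the vanishing subsums together, applying Dill's version \cite{Dill} of R\'emond's generalised Vojta inequality \cite{Rem05} to a product of different hyperplanes. Our use of it follows the treatment of tori by Vojta \cite{Voj} and R\'emond \cite{Rem02}. A $p$-adic field also contains algebraic numbers of arbitrarily small positive height, and for these we use a Frobenius congruence in the manner of Bombieri and Zannier \cite{BZ}. The devices of eliminating the coefficients by determinants and of grouping the roots by height are familiar from \cite{Schl,SSW,Sch}.

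\section{Preliminaries}

For the theory of heights we refer to \cite[Chapter~1]{BG}.

\begin{notation}
Throughout, $t\geq2$ is an integer, and
$$\Lambda:=\exp\exp(t^{10}).$$
We write $h$ for the absolute logarithmic Weil height on $\PP^n(\Qbar)$, defined with the maximum norm. For $y\in\Qbar^n$ we set $h^+(y):=h(1:y_1:\dots:y_n)$, and for $\alpha\in\Qbar$ we set $h(\alpha):=h(1:\alpha)$.
\end{notation}

We use the following standard estimates without further comment. Let $f$ be a tuple of integer polynomials in tuples of variables $y_1,\dots,y_r$. If each has degree at most $d_l$ in $y_l$, and the absolute values of its coefficients sum to at most $C\geq1$, then
$$h^+(f(y_1,\dots,y_r))\leq\sum_l d_l\,h^+(y_l)+\log C.$$
If $\xi$ is a root of a non-zero polynomial with tuple of coefficients $b$, then $h(\xi)\leq h^+(b)+\log2$.

Note also that if $u$ is a non-degenerate recurrence and $n_0\in\Z$, then $m\mapsto u(n_0+m)$ and $m\mapsto u(n_0-m)$ are non-degenerate recurrences of the same order.

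\section{Unit equations}

\subsection{Small solutions}

\begin{lemma}\label{l:small}
Suppose $w_1,\dots,w_n\in\Qbar^\times$ have sum $0$, and
$$h(w_1:\dots:w_n)\leq\frac1{2n\,(2n)!}.$$
Then for each coset of the group of roots of unity, the $w_\nu$ lying in that coset have sum $0$.
\end{lemma}
\begin{proof}
Write $h(w)$ for the projective height. Let $\ell>2n$ be prime, and let
$$S:=\sum_\nu w_\nu^\ell=\sum_\nu w_\nu^\ell-\Big(\sum_\nu w_\nu\Big)^\ell.$$
Then $|S|_v\leq|\ell|_v\max_\nu|w_\nu|_v^\ell$ at each finite place, and $|S|_v\leq n\max_\nu|w_\nu|_v^\ell$ at each infinite place. If $S\neq0$, the product formula gives $\ell h(w)\geq\log(\ell/n)>\frac12$.

Applying this to one prime factor at a time, we see that $\sum_\nu w_\nu^N=0$ whenever $Nh(w)\leq\frac12$ and all prime factors of $N$ exceed $2n$. With $Q:=(2n)!$, this applies to $N=1+jQ$ for $0\leq j<n$. By the Vandermonde determinant, the $w_\nu$ with any given value of $w_\nu^Q$ have sum $0$.
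\end{proof}

\subsection{The Vojta--R\'emond inequality}

We need the following case of \cite[Theorem~1.1]{Dill}.\footnote{In the notation there, $\theta=1$, $\omega=0$, $t_1=\tau$, $t_2=1$, $\delta_j=1$, and $Z$ consists of the products of the $a_j$-th powers of one coordinate from each factor. Our $c$ is an upper bound for $c_1$, $c_2$ and the $c_3^{(j)}$.} Heights of projective varieties are as in \cite{BGS}.

\begin{fact}\label{f:dill}
Let $n\geq2$, and let $X_j\subseteq\PP^{N_j}$, $j=1,\dots,n$, be irreducible projective varieties over $\Qbar$ of positive dimension. Let $U\subseteq\prod_jX_j$ be non-empty and open. Let $\X$ be an irreducible projective variety containing $U$ as an open subset, with a morphism to $\prod_jX_j$ extending the identity of $U$. Let $a=(a_1,\dots,a_n)$ be positive integers, and let $\NN$ be the pullback to $\X$ of $\mathcal O(a_1,\dots,a_n)$.

Let $\M$ be a nef line bundle on $\X$ such that $\NN\otimes\M$ is very ample. Suppose there is an injection $\NN\otimes\M\to\NN^{\otimes\tau}$ which is an isomorphism on $U$, and which takes a system $\Xi$ of homogeneous coordinates for $\NN\otimes\M$ to monomials of multidegree $\tau a$. Set $D:=\sum_j\dim X_j$, $\Psi:=\prod_{i=1}^D(3i+1)$, and
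$$c:=\Big((2\tau D)^D\max_j(N_j+1)\prod_j\deg X_j\Big)^{2\Psi}\cdot\prod_j(N_j+1)^D\cdot\max_j(h(X_j)+1).$$

Let $x\in U(\Qbar)$. Suppose that for all irreducible subvarieties $Y_j\subseteq X_j$ with $x_j\in Y_j$, the closure $\Y$ of $U\cap\prod_jY_j$ in $\X$ satisfies
$$(\M^{\dim\Y}\cdot\Y)\geq\prod_ja_j^{\dim Y_j}.$$
Suppose also that $a_j\geq ca_{j+1}$ for $j<n$, and that $h(x_j)\geq c$ for all $j$. Then
$$\sum_ja_jh(x_j)\leq c\Big(h(\Xi(x))-\sum_ja_jh(x_j)\Big).$$
\end{fact}

For tori, the intersection numbers are homogeneous in $a$, as in \cite{Voj,Rem02}. We give the proof of the form we need. If $T=\prod_jT_j$ is a product of tori, write $[a]$ for the endomorphism which raises the $j$-th factor to the power $a_j$.

\begin{lemma}\label{l:degree}
Let $Y_j\subseteq T_j$ be irreducible subvarieties and let $Y:=\prod_jY_j$. Let $\pi:T\to\Gm^{\dim Y}$ be a homomorphism which is dominant on $Y$. Then
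$$\deg\big((\pi\circ[a])|_Y\big)=\deg(\pi|_Y)\prod_ja_j^{\dim Y_j}.$$
\end{lemma}
\begin{proof}
Choose smooth complete toric compactifications $\overline T_j$ in which the closure $\overline Y_j$ meets every orbit properly \cite{Tev}. The $a_j$-th power map extends to a finite endomorphism of $\overline T_j$ preserving each orbit. The Chow groups are generated by orbit closures \cite[\S5.1]{Ful}, so pushforward multiplies $d$-dimensional classes by $a_j^d$. Hence in $\prod_j\overline T_j$,
$$[a]_*[\overline Y]=\prod_ja_j^{\dim Y_j}\,[\overline Y].$$

Let $W$ be the closure of $\ker\pi$. Both $\overline Y$ and $[a](\overline Y)$ meet every orbit properly, and the boundary of $W$ has dimension less than $\dim T-\dim Y$. So by Kleiman's transversality theorem applied on each orbit, a general translate of $W$ meets these two varieties only inside $T$, and transversally. Therefore $\deg(\pi|_Y)=(W\cdot\overline Y)$ and $\deg((\pi\circ[a])|_Y)=(W\cdot[a]_*[\overline Y])$.
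\end{proof}

\begin{definition}
For a non-empty finite set $R$, let $X_R\subseteq\Gm^R$ be defined by $\sum_{i\in R}z_i=1$. A point of $X_R$ is \defn{irredundant} if no non-empty subsum of $\sum_iz_i$ vanishes.
\end{definition}

\begin{lemma}\label{l:vojta}
Let $2\leq n\leq t$, and let $z_j\in X_{R_j}(\Qbar)$ for $j=1,\dots,n$, where $2\leq|R_j|<t$. Let $\chi_1,\dots,\chi_r$, with $r\leq t^3$, be characters of $\prod_j\Gm^{R_j}$, each of which is a coordinate or a quotient of coordinates from two different factors. Suppose $(\chi_1,\dots,\chi_r)$ is generically finite on $\prod_jY_j$ whenever the $Y_j\subseteq X_{R_j}$ are irreducible subvarieties with $z_j\in Y_j$.

If $a_j\geq\Lambda a_{j+1}$ for $j<n$, and $h^+(z_j)\geq\sqrt\Lambda$ for all $j$, then
$$\sum_ja_jh^+(z_j)\leq\sqrt\Lambda\,\sum_{\nu=1}^rh(\chi_\nu([a]z)).$$
\end{lemma}
\begin{proof}
Let $X_j\subseteq\PP^{|R_j|}$ be the hyperplane which is the closure of $X_{R_j}$, and let $U:=\prod_jX_{R_j}$. Let $\X\subseteq\prod_jX_j\times(\PP^1)^r$ be the closure of the graph of $(\chi_\nu\circ[a])_\nu$ on $U$. Let $\M_\nu$ be the pullback of $\mathcal O(1)$ from the $\nu$-th copy of $\PP^1$, and let $\M:=\bigotimes_\nu\M_\nu$. Then $\M$ is nef and $\NN\otimes\M$ is very ample. Taking for $\Xi$ the Segre--Veronese coordinates, we have
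$$h(\Xi(z))=\sum_ja_jh^+(z_j)+\sum_\nu h(\chi_\nu([a]z)).$$

Each $\chi_\nu\circ[a]$ is a quotient $A/B$ of monomials of multidegree $a$. If $(V:W)$ are the coordinates on the corresponding $\PP^1$, then $A/V=B/W$ is a global section of $\NN\otimes\M_\nu^{-1}$ with no zero on $U$. The product of these sections gives an injection as in Fact~\ref{f:dill}, with $\tau=r+1$.

Given $Y=\prod_jY_j$ containing $z$, choose $\dim Y$ of the $\chi_\nu$ which define a map $\pi$ dominant on $Y$. Since the $\M_\nu$ are nef, Lemma~\ref{l:degree} gives
$$(\M^{\dim\Y}\cdot\Y)\geq\deg\big((\pi\circ[a])|_Y\big)\geq\prod_ja_j^{\dim Y_j}.$$

Finally, $D\leq t^2$, $\tau\leq2t^3$, $N_j+1\leq t$, $\deg X_j=1$ and $h(X_j)\leq t^2$. So $\Psi\leq\exp(4t^3)$, and $c\leq\exp\exp(5t^3)\leq\sqrt\Lambda$. Now apply Fact~\ref{f:dill}.
\end{proof}

\subsection{Large solutions}

The point of the next result is that the sets $R_j$ may all be different.

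\begin{proposition}\label{p:large}
Let $(\alpha_i)_{i\in\Omega}$, where $|\Omega|<t$, be algebraic numbers of positive heights $h_i$. Let $m_1,\dots,m_n$ be positive integers with $m_{j+1}\geq\Lambda m_j$. For each $j$, let $R_j\subseteq\Omega$ be non-empty, let $H_j:=\max_{i\in R_j}h_i$, and let $z_j\in X_{R_j}(\Qbar)$ be irredundant. Suppose that for all $j$ and all $i\in R_j$,
$$m_jH_j\geq\Lambda\qquad\text{and}\qquad h(z_{j,i}\alpha_i^{-m_j})\leq\Lambda^{-t}m_jH_j.$$
Then $n<t$.
\end{proposition}
\begin{proof}
First, $h^+(z_j)\geq m_jH_j/2\geq\sqrt\Lambda$. In particular $|R_j|\geq2$.

List $\Omega$ in order of increasing height, and cut it into blocks wherever the ratio of consecutive heights exceeds $\Lambda$. Assign $j$ to the block in which the height $H_j$ occurs. It is enough to show that each block $\Gamma$ receives at most $|\Gamma|$ indices.

Suppose $\Gamma$ receives more. Among the indices assigned to it, choose a minimal set $J$ such that $|J|>|R|$, where $R:=\Gamma\cap\bigcup_{j\in J}R_j$. Then $2\leq|J|=|R|+1\leq t$. If $\Sigma\subseteq R$ is non-empty, then the $j\in J$ with $R_j\cap\Sigma=\emptyset$ form a proper subset of $J$, so by minimality there are at most $|R|-|\Sigma|$ of them. Thus
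\begin{equation}\label{e:hall}
|\{j\in J:R_j\cap\Sigma\neq\emptyset\}|>|\Sigma|.
\end{equation}

Write $Z_{j,i}$ for the coordinates on $\prod_{j\in J}\Gm^{R_j}$. Let $\chi=(\chi_\nu)_\nu$ consist of the characters
$$Z_{j,i}/Z_{l,i}\quad(j<l,\ i\in\Gamma\cap R_j\cap R_l)\qquad\text{and}\qquad Z_{j,i}\quad(i\in R_j\setminus\Gamma).$$
There are at most $t^3$ of them.

\begin{claim}
If $Y_j\subseteq X_{R_j}$ are irreducible subvarieties with $z_j\in Y_j$, then $\chi$ is generically finite on $\prod_{j\in J}Y_j$.
\end{claim}
\begin{proof}
Take independent generic points $y_j\in Y_j(\C)$ over $\Qbar$. Let $V_j\subseteq\C^{R_j}$ be the tangent space of $Y_j$ at $y_j$, in logarithmic coordinates. Let $F_j$ be the algebraic closure of $\Qbar(y_l:l<j)$.

We first check that $V_j$ contains no non-zero vector $\lambda$ with entries in $F_j$. If it did, then since $y_j$ is generic over $F_j$, the derivation $\sum_i\lambda_iZ_{j,i}\,\partial/\partial Z_{j,i}$ would preserve the ideal of $Y_j$ over $F_j$. Applying it repeatedly to $\sum_iZ_{j,i}-1$ and evaluating at $z_j$, we would get $\sum_i\lambda_i^sz_{j,i}=0$ for all $s\geq1$. Then the $z_{j,i}$ with any given non-zero value of $\lambda_i$ would have sum $0$, contrary to irredundancy.

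View $\C^R$ as a subspace of $\C^\Omega$. The kernel of the differential of $\chi$ on $\prod_jY_j$ at $(y_j)_j$ is identified with
$$E:=\{\lambda\in\C^R:\lambda|_{R_j}\in V_j\text{ for all }j\in J\}.$$
Suppose $E\neq0$, and let $\Sigma\subseteq R$ be the union of the supports of its elements. Starting from $\C^\Sigma$, impose the conditions $\lambda|_{R_j}\in V_j$ in increasing order of $j$. The space reached just before the $j$-th condition is defined over $F_j$ and contains $E$. So if $R_j$ meets $\Sigma$, this space has a vector over $F_j$ with non-zero restriction to $R_j$, and the $j$-th condition lowers the dimension. By \eqref{e:hall}, the dimension drops more than $|\Sigma|$ times, which is impossible.
\end{proof}

Let $H:=\min_{i\in\Gamma}h_i$. For $j\in J$ we have $H\leq H_j\leq\Lambda^{t-1}H$, so $h(z_{j,i}\alpha_i^{-m_j})\leq m_jH/\Lambda$. Also $h_i<H/\Lambda$ for $i\in R_j\setminus\Gamma$.

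Set $\mu:=\prod_{j\in J}m_j$ and $a_j:=\mu/m_j$. Then $h(\chi_\nu([a]z))\leq2\mu H/\Lambda$ for every $\nu$; for characters of the first kind, this is because the factors $\alpha_i^\mu$ cancel. So Lemma~\ref{l:vojta} gives
$$\frac{\mu H}2\leq\sum_{j\in J}a_jh^+(z_j)\leq\frac{2t^3\mu H}{\sqrt\Lambda},$$
which contradicts $\sqrt\Lambda>4t^3$.
\end{proof}

\section{Sparse sequences of zeros}

\begin{definition}
A sequence of integers $m_1<\dots<m_N$ is \defn{sparse} if $m_1\geq\exp(\Lambda)$ and $m_{j+1}\geq m_j^\Lambda$ for $j<N$.
\end{definition}

\begin{theorem}\label{t:sparse}
Let $u$ be a non-degenerate recurrence of order at most $t$ over a field of characteristic $0$. Then every sparse sequence of zeros of $u$ has length at most $6t$.
\end{theorem}

\begin{remark}
This is sharp up to the constant $6$. By linear algebra, any $t-1$ integers are zeros of some simple recurrence with roots among $1,2,\dots,t$.
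\end{remark}

\subsection{Reductions}

\begin{lemma}\label{l:spec}
It suffices to prove Theorem~\ref{t:sparse} over $\Qbar$.
\end{lemma}
\begin{proof}
Let $B$ be the $\Q$-algebra generated by the roots, the non-zero coefficients of the $P_i$, and the inverses of all these. By Noether normalisation, $B$ is generated by some number $d$ of elements as a module over a polynomial subring $B_0$. Let $N$ be a common multiple of the orders of the roots of unity of degree at most $d$ over $\Q$.

The element $g:=\prod_{i<j}(\alpha_i^N-\alpha_j^N)$ is non-zero, so it divides a non-zero $g_0\in B_0$. Choose a homomorphism $B_0\to\Q$ not killing $g_0$, and extend it to a homomorphism $B\to\Qbar$. The image has degree at most $d$, and $g$ is not killed. So the specialised recurrence is non-degenerate, and it vanishes wherever $u$ does.
\end{proof}

The next lemma replaces the coefficients of $u$, whose heights are unknown, by small ones. For $b,y\in\Qbar^A$ with $y\neq0$, call $b$ a \defn{minimal relation} for $y$ if $\sum_{a\in A}b_ay_a=0$, but $\sum_{a\in J}b_ay_a\neq0$ for every non-empty proper subset $J$ of the support of $y$.

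\begin{lemma}\label{l:relation}
Let $|A|\leq t$, and let $c$ be a minimal relation for $y\in\Qbar^A$. Suppose $y$ lies in the span of vectors $y_1,\dots,y_r$ with $c\cdot y_l=0$ and $h^+(y_l)\leq B$. Then $y$ has a minimal relation $b$ with $h^+(b)\leq tB+2t^2$.
\end{lemma}
\begin{proof}
We may assume the $y_l$ are linearly independent, so $r<t$. By Cramer's rule, their annihilator has a basis of at most $t$ vectors whose entries are zero or signed $r\times r$ minors of the matrix $(y_l)_l$.

Each of the fewer than $2^t$ forms $b\mapsto\sum_{a\in J}b_ay_a$ in the definition is non-zero on this annihilator, since it is non-zero at $c$. So their product is non-zero at some combination $b$ of the basis vectors with coefficients in $\{0,\dots,2^t\}$. Then $b$ is a minimal relation for $y$, and $h^+(b)\leq rB+\log(t\,2^t\,t!)\leq tB+2t^2$.
\end{proof}

\subsection{Counting sparse zeros}

\begin{proof}[Proof of Theorem~\ref{t:sparse}]
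Let $m_1<\dots<m_N$ be a sparse sequence of zeros. Set
$$L_j:=\log m_j\qquad\text{and}\qquad\rho:=\exp(-\Lambda/2),$$
so that $L_1\geq\Lambda$ and $L_{j+1}\geq\Lambda L_j$.

By Lemma~\ref{l:spec} we may work over $\Qbar$, and dividing \eqref{e:rec} by $\alpha_1^n$ we may assume $\alpha_1=1$. Let $h_i:=h(\alpha_i)$. Then $h_1=0$, and $h_i>0$ for $i>1$ by non-degeneracy. Write
$$u(n)=\sum_{(i,s)\in A}c_{i,s}\,n^s\alpha_i^n,$$
where $|A|\leq t$ and all $c_{i,s}$ are non-zero.

We begin by discarding the at most $t$ indices $j$ with $P_1(m_j)=0$. For each other $j$, partition the sum $u(m_j)=0$ into minimal vanishing subsums. Since $P_1(m_j)\neq0$, one of them, indexed by $I_j\subseteq A$ say, involves both $\alpha_1$ and some other root. Let $R_j$ be the set of $i>1$ occurring in $I_j$, and set
$$H_j:=\max_{i\in R_j}h_i,\qquad\eta_j:=m_jH_j.$$
Let $y_j\in\Qbar^A$ have entry $m_j^s\alpha_i^{m_j}$ at each $(i,s)\in I_j$, and entry $0$ elsewhere. Then $c$ is a minimal relation for $y_j$, and
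\begin{equation}\label{e:hy}
h^+(y_j)\leq tL_j+t\eta_j.
\end{equation}

\begin{claim}\label{c:sep}
After discarding at most $t$ more indices, we have:
\begin{enumerate}[(i)]
\item each $j$ is either \defn{large}, meaning $\eta_j\geq m_j^{3/4}$, or \defn{small}, meaning $\eta_j\leq m_j^{-3/4}$;
\item if $l\neq j$ and $\eta_l\leq\eta_j$, then $\eta_l\leq\rho\eta_j$.
\end{enumerate}
\end{claim}
\begin{proof}
Let $G:=\{0\}\cup\{\log h_i:i>1\}$. Discard $j$ if two elements of $G$ have difference $\Delta\in[L_j/4,4L_j]$. If $g$ is the largest gap between consecutive elements of $G$ lying between these two, then $g\leq\Delta\leq tg$, so $L_j\in[g/4,4tg]$. There are fewer than $t$ gaps, and each accounts for at most one $j$ because $\Lambda>16t$.

For each remaining $j$, we have $|L_j+\Delta|\geq\frac34L_j$ for all $\Delta\in G-G$. Taking $\Delta=\log H_j$ gives (i). For $l<j$, taking $\Delta=\log H_j-\log H_l$ gives
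$$|\log\eta_j-\log\eta_l|\geq\tfrac34L_j-L_l\geq\Lambda/2,$$
and hence (ii).
\end{proof}

\begin{claim}
There are at most $2t$ large indices.
\end{claim}
\begin{proof}
Order the large indices by the size of $\eta_j$. For all but at most $t$ of them, $y_j$ lies in the span of its predecessors. Fix such a $j$.

Since $j$ is large and $m_j\geq\exp(\Lambda)$, we have $1\leq L_j\leq m_j^{1/4}\leq\rho\eta_j$. By \eqref{e:hy} and Claim~\ref{c:sep}(ii), each predecessor satisfies $h^+(y_l)\leq2t\eta_l\leq2t\rho\eta_j$. So by Lemma~\ref{l:relation}, $y_j$ has a minimal relation $b$ with $h^+(b)\leq4t^2\rho\eta_j$.

For $i\in R_j\cup\{1\}$, let $d_i:=\sum_{s:(i,s)\in I_j}b_{i,s}m_j^s$. By minimality the $d_i$ are non-zero, and
$$z_{j,i}:=-\frac{d_i}{d_1}\,\alpha_i^{m_j}\qquad(i\in R_j)$$
defines an irredundant point of $X_{R_j}$. Moreover $m_jH_j=\eta_j\geq\Lambda$, and
$$h(z_{j,i}\alpha_i^{-m_j})\leq h^+(b)+tL_j+\log t\leq6t^2\rho\eta_j\leq\Lambda^{-t}m_jH_j.$$
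By Proposition~\ref{p:large}, there are fewer than $t$ such $j$.
\end{proof}

\begin{claim}
There are at most $2t$ small indices.
\end{claim}
\begin{proof}
First order the small indices by the size of $m_j$. For all but at most $t$ of them, $y_j$ lies in the span of its predecessors. Let $S$ be the set of such indices, and let $j\in S$.

By \eqref{e:hy}, each predecessor satisfies $h^+(y_l)\leq2tL_l\leq2tL_j/\Lambda$. So $y_j$ has a minimal relation $b$ with $h^+(b)\leq4t^2L_j/\Lambda$. Now $m_j$ is a root of the polynomial
$$\sum_s\Big(\sum_{i:(i,s)\in I_j}b_{i,s}\alpha_i^{m_j}\Big)X^s.$$
Its tuple of coefficients has $h^+$ at most $h^+(b)+t\eta_j+\log t\leq6t^2L_j/\Lambda$, which is less than $h(m_j)-\log2$. So the polynomial is zero. By minimality, only one exponent $s$ occurs in $I_j$. Dividing $y_j$ by $m_j^s$, we obtain a vector $x_j$ with entry $\alpha_i^{m_j}$ at each $(i,s)\in I_j$, and with $h^+(x_j)\leq t\eta_j$.

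It remains to show that $(x_j)_{j\in S}$ is linearly independent, since then $|S|\leq t$. If not, some $x_j$ lies in the span of independent vectors $x_{l_1},\dots,x_{l_r}$ with $\eta_{l_\nu}<\eta_j$. Here $r<|A|$, as $c$ annihilates these vectors. All maximal minors of the matrix with rows $x_j,x_{l_1},\dots,x_{l_r}$ vanish. Each minor is a sum of at most $t!$ non-zero terms of the form
$$\pm\,\alpha_i^{m_j}\prod_{\nu=1}^r\alpha_{i_\nu}^{m_{l_\nu}},$$
and the tuple of these terms has height at most $t^2\eta_j\leq1/\Lambda$. Since $2n\,(2n)!\leq\Lambda$ for $n\leq t!$, Lemma~\ref{l:small} shows that the terms in each coset of the roots of unity have sum $0$.

Suppose two terms in the same coset take the entries $\alpha_i^{m_j}$ and $\alpha_{i'}^{m_j}$ from the row $x_j$. By Claim~\ref{c:sep}(ii),
$$m_j|h_i-h_{i'}|\leq m_jh(\alpha_i/\alpha_{i'})\leq2t\rho\eta_j,$$
so $|h_i-h_{i'}|<H_j/t$. But the heights of the at most $t$ roots occurring in $I_j$ include both $0$ and $H_j$, so they leave a gap of length at least $H_j/t$. Let $J\subset I_j$ be the non-empty proper subset lying below this gap, and let $x_j'$ be obtained from $x_j$ by replacing its entries outside $J$ by $0$.

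No coset contains terms from both sides of the gap. So the minors still vanish when $x_j$ is replaced by $x_j'$. Hence $x_j'$ lies in the span of the $x_{l_\nu}$, and $c\cdot x_j'=0$. This is impossible, as $c$ is a minimal relation for $x_j$.
\end{proof}

We discarded at most $2t$ indices, and at most $4t$ remain. So $N\leq6t$.
\end{proof}

\section{Skolem's method at a bad prime}\label{s:padic}

Let $v$ be the valuation on $\C_p$ with $v(p)=1$. Recall that $\log$ is an isomorphism from $\{\theta:v(\theta-1)\geq2\}$ to $\{\omega:v(\omega)\geq2\}$, with inverse $\exp$. In particular the first group is torsion-free.

\subsection{Exponential polynomials}

The following is a standard ingredient of the $p$-adic method; compare \cite{vdPS}.

\begin{lemma}\label{l:weier}
Let $F(z)=\sum_iP_i(z)\exp(\omega_iz)$, where the $\omega_i\in\C_p$ are distinct with $v(\omega_i)\geq2$, and the $P_i\in\C_p[z]$ are non-zero. Let $\tau:=\sum_i(\deg P_i+1)\geq1$. Then there are $\kappa\in\Q$ and a multiset $B$ of at most $2\tau-2$ elements of $\C_p$, each of non-negative valuation, such that for all $n\in\Z$,
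$$v(F(n))=\kappa+\sum_{\beta\in B}v(n-\beta).$$
\end{lemma}
\begin{proof}
Write $F(z)=\sum_sg_sp^{2s}z^s/s!$. The sequence $(g_s)_s$ is non-zero, and it satisfies the linear recurrence relation with characteristic polynomial $\prod_i(X-\omega_i/p^2)^{\deg P_i+1}$. This polynomial is monic of degree $\tau$ and has integral coefficients. So after scaling $F$, we have $v(g_s)\geq0$ for all $s$, with equality for some $s<\tau$.

Thus some coefficient of $F$ has valuation at most $2\tau-2$. Since $v(s!)\leq s$, the coefficient of $z^s$ always has valuation at least $s$. So $F$ has Weierstrass degree at most $2\tau-2$ on the closed unit disc, and the preparation theorem gives the result.
\end{proof}

\subsection{Towers of zeros}

\begin{lemma}\label{l:tower}
Let $Z$ be a set of non-negative zeros of a non-degenerate recurrence of order at most $t$. Suppose $m'\geq m+2^{m/(2t)}$ whenever $m<m'$ lie in $Z$. Then $|Z|\leq148t$.
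\end{lemma}
\begin{proof}
For each integer $r\geq0$, the interval $[2tr,2t(r+1))$ contains at most $1+2t\cdot2^{-r}$ elements of $Z$. So at most $132t$ elements are less than $256t^2$.

If $m<m'<m''$ are among the other elements, then $m'\geq2^{8\sqrt m}\geq m^2\geq4tm$, and hence $m''\geq4^m\geq\exp(m)$. Take every second one of these elements, starting with the least, and then drop the first four of those taken. What is left consists of integers $m\geq\exp(\Lambda)$, and for these $\exp(m)\geq m^\Lambda$. So it is sparse, and Theorem~\ref{t:sparse} gives
$$|Z|\leq132t+2(6t+4)\leq148t.\qedhere$$
\end{proof}

\subsection{Concluding the count}

\begin{theorem}\label{t:Cp}
Let $u$ be a recurrence of order at most $t$ over $\C_p$. Suppose that every quotient $\theta$ of two of its roots satisfies $|v(\theta)|\geq1$ or $v(\theta-1)\geq2$. Then $u$ has at most $600t^2$ zeros.
\end{theorem}
\begin{proof}
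The hypothesis implies that $u$ is non-degenerate. Group the roots by valuation, and choose a root $\gamma_a$ from each group. Then
$$u(n)=\sum_a\gamma_a^nF_a(n),$$
where each $F_a$ is as in Lemma~\ref{l:weier}. Let $\tau_a$, $\kappa_a$ and $B_a$ be the corresponding data, so $\sum_a\tau_a\leq t$. If there is only one group, the zeros of $u$ lie in $B_a$ and we are done. So assume there are at least two.

Let $\ell_a(x):=\kappa_a+v(\gamma_a)x$, so that $v(\gamma_a^nF_a(n))\geq\ell_a(n)$ for $n\in\Z$. The closed intervals
$$J_a:=\{x\in\R:\ell_a(x)\leq\ell_b(x)\text{ for all }b\}$$
cover $\R$. Let $n\in J_a$ be a zero of $u$. By the ultrametric inequality, there is $b\neq a$ with
$$\sum_{\beta\in B_a}v(n-\beta)\geq\ell_b(n)-\ell_a(n).$$
The affine function $\ell_b-\ell_a$ is non-negative on $J_a$, and its slope has absolute value at least $1$. So the right hand side is at least $|n-x_0|$ for some finite endpoint $x_0$ of $J_a$. It follows that
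\begin{equation}\label{e:close}
v(n-\beta)\geq\frac{|n-x_0|}{2t}
\end{equation}
for some $\beta\in B_a\cup\{0\}$. (We add $0$ to cover the case where $B_a$ is empty, in which $n=x_0$.)

There are at most $2\sum_a(2\tau_a-1)\leq4t$ ways to choose $a$, the left or right endpoint of $J_a$, and $\beta$. Fix one, and consider the zeros $n\in J_a$ satisfying \eqref{e:close}. Write $n=\lceil x_0\rceil+m$ if $x_0$ is the left endpoint, and $n=\lfloor x_0\rfloor-m$ if it is the right. Then $0\leq m\leq|n-x_0|$.

If $m<m'$ both arise, then $v(m'-m)\geq m/(2t)$ by \eqref{e:close}, so $m'-m\geq2^{m/(2t)}$. By Lemma~\ref{l:tower}, at most $148t$ values of $m$ arise. Hence $u$ has at most $4t\cdot148t\leq600t^2$ zeros.
\end{proof}

\section{Skolem--Mahler--Lech consequences}

Theorem~\ref{t:main} is the last assertion of the following statement, which also covers degenerate recurrences. (A recurrence of order $1$ has no zeros.)

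\begin{theorem}\label{t:local}
Let $K$ be a finite extension of $\Q_p$, with ramification index $e$ and residue field of cardinality $q$. Set
$$M:=(q-1)\,p^{\lceil\log_pe\rceil+1}<p^2eq.$$
Let $u$ be a recurrence of order at most $t$ over an extension of $K$, with roots in $K$. Then the zero set of $u$ consists of some residue classes modulo $M$ and at most $600Mt^2$ further integers. If $u$ is non-degenerate, no residue classes occur.
\end{theorem}
\begin{proof}
Let $\theta\in K^\times$. If $v(\theta)\neq0$, then $|v(\theta^M)|\geq M/e\geq1$. If $v(\theta)=0$, then $v(\theta^{q-1}-1)\geq1/e$. For $v(x)>0$ we have
$$v((1+x)^p-1)\geq\min(pv(x),v(x)+1),$$
and applying this $\lceil\log_pe\rceil+1$ times gives $v(\theta^M-1)\geq2$.

Fix $r\in\Z$, and let $w(n):=u(Mn+r)$. Either $w$ is identically zero, or it is a recurrence of order at most $t$ with roots among the $\alpha_i^M$. The first case does not occur if $u$ is non-degenerate, since the $\alpha_i^M$ are then distinct.

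In the second case, apply to the coefficients of $w$ a $K$-linear map to $K$ which does not kill all of them. This gives a recurrence over $K$ which vanishes wherever $w$ does, and which satisfies the hypothesis of Theorem~\ref{t:Cp}. So $w$ has at most $600t^2$ zeros.
\end{proof}

\begin{corollary}\label{c:fg}
Let $u$ be a non-degenerate recurrence of order $t$ in characteristic $0$.
\begin{enumerate}[(i)]
\item If its roots lie in a number field of degree $d$, then $u$ has at most $2400\cdot2^d\,t^2$ zeros.
\item If each root has degree at most $d$ over a finitely generated field $K_0$, then $u$ has at most $Ct^2$ zeros, where $C$ depends only on $K_0$ and $d$.
\end{enumerate}
\end{corollary}
\begin{proof}
Applying a linear map as in the previous proof, we may assume that the coefficients lie in the field generated by the roots.

For (i), complete at a prime above $2$, of ramification index $e$ and residue degree $f$. Then $e\,2^f\leq2^{ef}\leq2^d$, and Theorem~\ref{t:local} applies.

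For (ii), note that $\Q_2$ has infinite transcendence degree, so $K_0$ embeds in a finite extension $K_1$ of $\Q_2$. Inside an algebraic closure, $K_1$ has only finitely many extensions of degree at most $d$. Apply Theorem~\ref{t:local} to their compositum.
\end{proof}

\begin{remark}
Theorem~\ref{t:local} places no restriction on the degrees or heights of the roots. For example, it gives $O(t^2)$ zeros, with an absolute constant, for every non-degenerate recurrence over $\Q$ whose characteristic polynomial splits over $\Q_2$. Such a polynomial may well be irreducible over $\Q$.
\end{remark}

\begin{question}
Can the dependence on $K$ in Theorem~\ref{t:main} be removed? By \cite{BB}, the exponent $2$ would then be optimal. In our proof the field enters only through the modulus $M$.

For fixed $K$, on the other hand, we know no lower bound better than linear in $t$. Is the number of zeros then $O_K(t)$, as it is for real roots by Rolle's theorem?
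\end{question}

\end{document}
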